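\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\oa}{\mathfrak F}
\newcommand{\bS}{\mathbb S}
\newcommand{\CC}{\mathbb C}
\newcommand{\h}{\mathbf h}
\newcommand{\e}{\mathbf e}
\newcommand{\un}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\Lot}[1]{\otimes^{\mathbb L}_{#1}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\SkCat}{\operatorname{SkCat}}
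\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Repq}{\operatorname{Rep}_q}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title[Skein modules and ribbon cobordisms]{Derived skein modules and four-dimensional ribbon cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the skein theory of a quantum group at generic $q$ to dimension four. We construct derived skein modules of 3-manifolds, natural under homeomorphisms, and show that four-dimensional cobordisms built from 1- and 2-handles act on them. The maps are invariant, up to sign, under handle slides and cancellations.

A 2-handle acts through a \emph{derived Kirby colour}, an extension class of degree $\dim G$ between the skein modules of two solid tori. It comes from a duality theorem for the reflection equation algebra. We prove that it is the only local choice, and that no further extension to 3-handles exists.

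As an application, every ribbon rational homology cobordism induces a map of ordinary skein modules which preserves the Witten--Reshetikhin--Turaev invariants at almost all levels, up to a non-zero integer. Likewise, given a ribbon concordance of links, all coloured Jones polynomials of the lower link are obtained from the upper link by inserting one fixed skein in its complement.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a simple, simply connected complex algebraic group, and let $d=\dim G$. The moduli stack of $G$-local systems makes sense on a manifold of any dimension. The quantizations of these stacks are expected to form a four-dimensional topological field theory, the one which Kapustin and Witten \cite{KW} related to geometric Langlands duality.

The lower-dimensional part of this theory is well developed. Ben-Zvi, Brochier and Jordan \cite{BBJ1,BBJ2} obtained its value on a surface, the quantum character variety, by integrating the braided category $\cA=\Repq G$. Its value on a closed 3-manifold is modelled by the skein module. For generic $q$ this space is finite-dimensional \cite{GJS}, and its completion is a Donaldson--Thomas cohomology group of the character stack \cite{GS}.

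The fourth dimension has been missing. In skein theory a four-dimensional 2-handle acts by inserting the Kirby colour $\sum_\lambda\dim(V_\lambda)V_\lambda$, or a substitute for it. The known constructions \cite{Wa,BD,CGHP} need a finiteness condition which $\Repq G$ lacks at generic $q$. The generic theory has therefore been constructed only up to dimension three \cite{BJS,GJS}. The question of what its derived version assigns to a 4-manifold is raised in \cite[\S1.4]{Bai}.

We show that the Kirby colour does exist at generic $q$, in cohomological degree $d$. The paper contains the following results.

\begin{itemize}[leftmargin=14pt]
\item We construct derived skein modules of 3-manifolds with boundary, together with their excision isomorphisms and the action of homeomorphisms (Theorem~\ref{thm:derived}).
\item We extend them to a field theory on four-dimensional cobordisms made of 1- and 2-handles, known as \emph{ribbon cobordisms} (Theorem~\ref{thm:main}).
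\item We prove that this extension is unique among local ones, and that it cannot be continued to 3-handles (Theorem~\ref{thm:sharp}).
\item We compute the effect of the new maps on Witten--Reshetikhin--Turaev invariants (Theorem~\ref{thm:wrt}). This gives constraints on ribbon homology cobordism and ribbon concordance whose statements involve no derived categories.
\end{itemize}

\subsection{Derived skein modules}
A \emph{marked 3-manifold} is a compact oriented 3-manifold $M$ with a compact subsurface $P\subset\partial M$, where neither $M$ nor $P$ has a closed component. Skeins may end on $P$. We call $\partial M\setminus P$ the \emph{wall}. A \emph{cut} is a properly embedded compact oriented surface without closed components, whose boundary lies in the wall.

The skein module $\Sk(M)$ is a module over the skein category of $P$. Such modules form the quantum character variety $\int_P\cA$, and we write $\cD(P)$ for its derived category.

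\begin{theorem}\label{thm:derived}
To each marked 3-manifold $M$ is attached an object $\bS(M)\in\cD(P)$, well defined up to canonical isomorphism, with the following properties.
\begin{enumerate}
\item We have $H_0\bS(M)=\Sk(M)$, and $H_i\bS(M)=0$ for $i<0$.
\item Homeomorphisms of marked manifolds act functorially. The end of an ambient isotopy supported away from $P$ acts as the identity.
\item If a cut $\Sigma$ divides $M$ into $M_1$ and $M_2$, there is a natural isomorphism
\[\bS(M_1)\Lot{\Sigma}\bS(M_2)\cong\bS(M).\]
These isomorphisms are associative for disjoint cuts.
\end{enumerate}
\end{theorem}

For a closed connected 3-manifold $Y$ with a chosen ball, let $Y^\circ$ be the complement of the ball, with $P=\emptyset$. We put
\[S_*(Y)=H_*\bS(Y^\circ),\qquad\text{so that}\qquad S_0(Y)=\Sk(Y).\]

\subsection{The derived Kirby colour}
A ribbon cobordism $W:M_-\to M_+$ is built on $M_-\times I$ from four-dimensional handles of index 1 and 2, attached in the interior. The handle structure is part of the data. It is considered up to \emph{2-equivalence} \cite{BP,BD}, the relation generated by isotopies, handle slides and cancellations of 1-handles against 2-handles. Let $\chi(W)$ be the number of 2-handles minus the number of 1-handles.

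\begin{theorem}\label{thm:main}
Every ribbon cobordism $W:M_-\to M_+$ of connected marked 3-manifolds induces a morphism
\[Z(W):\bS(M_-)\longrightarrow\bS(M_+)[d\,\chi(W)]\]
in $\cD(P)$. Up to sign, it depends only on the 2-equivalence class of $W$. These morphisms are compatible with composition, and with gluing a further 3-manifold to $M_\pm$ along a cut.

In particular a ribbon cobordism of closed 3-manifolds, with handles attached away from the chosen ball, gives maps $S_i(Y_-)\to S_{i-d\chi(W)}(Y_+)$. If $\chi(W)=0$, it gives a map of ordinary skein modules
\[Z(W):\Sk(Y_-)\longrightarrow\Sk(Y_+).\]
\end{theorem}

Even the last map passes through higher homology, since each 1-handle raises degree by $d$ and each 2-handle lowers it by $d$.

The construction starts from the rule of \cite{BBJ2} for sealing a puncture: one takes the tensor product with the counit of the reflection equation algebra $\oa$. We prove that, in the derived category, this operation agrees with taking homomorphisms out of the counit, up to a shift by $d$. At $q=1$ this is the self-duality of the Koszul complex of the point $e\in G$. One may think of the 2-handle map as a quantized Gysin map for the condition that a holonomy be trivial.

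Call a handle map \emph{local} if it is induced, through excision, by one homogeneous morphism attached to a standard model of the handle (Section~\ref{sec:models}).

\begin{theorem}\label{thm:sharp}
Let $R$ and $R'$ be the solid tori removed and inserted in an integral surgery, both marked by their common boundary $F$ with one disc deleted.
\begin{enumerate}
\item The space $\Ext^j_F(\Sk(R),\Sk(R'))$ is one-dimensional for $j=d$, and zero otherwise.
\item Any theory with local 1- and 2-handle maps, in which cancelling pairs act by $\pm\id$, has the form $\pm c^{\chi(W)}Z(W)$ for a non-zero scalar $c$.
\item A 2-handle attached along a $0$-framed unknot in a ball acts by zero. Hence no such theory has 3-handle maps satisfying handle cancellation.
\end{enumerate}
\end{theorem}

We call a generator $\Omega$ of the line in (1) the \emph{derived Kirby colour}.

\subsection{Ribbon cobordisms and quantum invariants}
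Skein modules are taken over $k=\CC(v)$, where $v$ is a suitable root of $q$. Fix a sequence of distinct roots of unity $\xi_j$ such that the semisimplified category of tilting modules at $v=\xi_j$ is modular. Let $\cK$ be the ring of complex sequences modulo those which are eventually zero. It is a $k$-algebra through $v\mapsto(\xi_j)$. Following Gilmer and Masbaum \cite{GM}, we collect the Witten--Reshetikhin--Turaev invariants of skeins into a $k$-linear \emph{evaluation map}
\[\ev_Y:\Sk(Y)\longrightarrow\cK,\qquad x\longmapsto\big(\tau_j(Y,x)\big)_j.\]

\begin{theorem}\label{thm:wrt}
There is an integer $r\geq1$, depending only on $\cA$, with the following property. For every ribbon cobordism $W:Y_-\to Y_+$ of closed connected 3-manifolds with $H_*(W,Y_-;\mathbb Q)=0$, we have
\[\ev_{Y_+}\circ\, Z(W)=\pm\,|H_1(W,Y_-;\mathbb Z)|^{r}\,\ev_{Y_-}.\]
\end{theorem}

\begin{corollary}\label{cor:span}
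In this situation $\ker Z(W)\subset\ker\ev_{Y_-}$, and the image of $\ev_{Y_-}$ is contained in the image of $\ev_{Y_+}$.
\end{corollary}

For $G=SL_2$ this says that the sequence of invariants of any link in $Y_-$ is, at almost all levels, a fixed linear combination of the invariants of finitely many links in $Y_+$. The coefficients are rational functions of the root of unity. So the dimension of the image of $\ev_Y$, which is finite by \cite{GJS}, cannot decrease along a ribbon rational homology cobordism. Neither can the largest exponential growth rate of a sequence in that image. Such growth rates are the subject of the volume conjecture of \cite{CY}.

There is a version for links. Recall that a concordance from $L_-$ to $L_+$ in $S^3\times I$ is \emph{ribbon} if it has only births and saddles \cite{Go}. Write $\langle\cdot\rangle\in k$ for the Reshetikhin--Turaev evaluation of a skein in $S^3$, and $L^{\boldsymbol\lambda}$ for a link with $0$-framed components coloured by dominant weights $\boldsymbol\lambda$.

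\begin{corollary}\label{cor:jones}
If there is a ribbon concordance from $L_-$ to $L_+$, then there is one skein $x\in\Sk(S^3\setminus L_+)$ such that
\[\langle L_+^{\boldsymbol\lambda}\cup x\rangle=\langle L_-^{\boldsymbol\lambda}\rangle\qquad\text{for all colourings }\boldsymbol\lambda.\]
\end{corollary}

\subsection{Earlier work}
The derived tensor product over a punctured Heegaard surface was proposed as a derived skein module in \cite[Remark 1]{GJS}, and $\bS(Y^\circ)$ is its invariant part. Bai \cite{Bai} gave axioms for derived skein modules, related them to the blob complex \cite{MW}, and proved finiteness theorems. He leaves aside the coherence of the isomorphisms between presentations and the action of diffeomorphisms. We need both, so Theorem~\ref{thm:derived} is proved directly, by adapting the collapsing argument familiar from piecewise linear proofs of the Reidemeister--Singer theorem. Koszul resolutions of the counit of $\oa$ appear in \cite{JR} for $SL_2$ and $GL_2$.

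Extending a skein theory one handle at a time is Walker's method \cite{Wa}. We carry it out with Juh\'asz's relations \cite{Ju}, as is done in \cite{CGHP}. Letting a 1-handle act by a class of top degree follows Heegaard Floer theory \cite{OS}. Floer and Khovanov homologies obstruct ribbon cobordisms by \cite{Ze,LZ,DLVW}, and Eisermann \cite{Ei} found a constraint on the Jones polynomial of a ribbon link. The factor in Theorem~\ref{thm:wrt} is a quantum form of the degree computation of Gerstenhaber and Rothaus \cite{GR}, which Gordon \cite{Go} applied to ribbon concordance.

\begin{remark}
We do not prove that $Z(W)$ depends only on the diffeomorphism type of $W$. Two ribbon structures on one manifold are in general compared through 3-handles, and Theorem~\ref{thm:sharp}(3) rules out that route. Nor do we prove that $Z(W)$ is always injective in Corollary~\ref{cor:span}; the evaluation map can have a kernel \cite{Ki}.
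\end{remark}

\section{Skein modules and gluing}

\noindent\textbf{Assumptions.} We let $\cA$ be the category of finite-dimensional type 1 modules over $U_q\mathfrak g$, defined over $k=\CC(v)$, with a fixed ribbon structure. For $SL_2$ one may take the structure giving the Kauffman bracket. The category is semisimple, with simple objects $V_\lambda$. Manifolds are compact, oriented and piecewise linear, and homeomorphisms preserve orientation. We use the standard facts on regular neighbourhoods, collapsing and isotopy in \cite{Hu}. Complexes are graded homologically, with $H_i(C[j])=H_{i-j}(C)$.

\subsection{Skein categories}
We follow \cite{Wa,Co,GJS}. An object of $\SkCat(P)$ is a \emph{labelling} of the surface $P$, that is, a finite set of framed points labelled by objects of $\cA$. Morphisms are combinations of $\cA$-labelled ribbon graphs in $P\times I$, modulo the relations which hold in a ball. A \emph{$P$-module} is a linear presheaf on $\SkCat(P)$, and it is \emph{free} if it is a direct sum of representable presheaves. By \cite{Co}, $P$-modules form the category $\int_P\cA$.

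If $P\subset\partial M$, the skein modules of $M$ with endpoints at the labellings of $P$ form a $P$-module $\Sk(M)$. Reversing the orientation of $P$ exchanges left and right modules. We write $\ot_P$ for the coend over $\SkCat(P)$, and $\Lot P$ for its derived functor, computed by the bar complex.

\begin{theorem}[{\cite{Wa}; see also \cite[\S2]{GJS}}]\label{thm:glue}
Let $M'$ be obtained from $M$ by identifying two disjoint subsurfaces $\Sigma$ and $\overline\Sigma$ of $\partial M$, possibly with boundary. For each labelling of the remaining boundary, gluing of skeins is an isomorphism
\[\int^{x\in\SkCat(\Sigma)}\Sk(M;x,x)\cong\Sk(M').\]
\end{theorem}

When $\Sigma$ is a disc, the coend is a direct sum over the simple labels $V_\lambda$. In general, for $M=M_1\cup_\Sigma M_2$, projection to $H_0$ gives a \emph{gluing map}
\begin{equation}\label{eq:glue}
\Sk(M_1)\Lot\Sigma\Sk(M_2)\longrightarrow\Sk(M).
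\end{equation}
Gluing maps along disjoint surfaces commute.

\subsection{Free modules}
We call $M$ a \emph{compression body over} $\Sigma\subset\partial M$ if disjoint proper discs missing $\Sigma$ cut it into a collar $\Sigma\times I$ and some balls. Disjoint curves $\alpha_1,\dots,\alpha_n\subset\partial M$ are \emph{primitive} if there are disjoint proper discs $\Delta_i$ meeting $\alpha_j$ transversally in $\delta_{ij}$ points.

\begin{lemma}\label{lem:free}
Suppose that $M$ is a compression body over $\Sigma$, or that $\Sigma$ is the union of annular neighbourhoods of primitive curves. Then $\Sk(M)$ is a free $\Sigma$-module, for each labelling of $\partial M\setminus\Sigma$. In particular \eqref{eq:glue} is a quasi-isomorphism if one of the two pieces has this form.
\end{lemma}

\begin{proof}
In both cases discs missing $\Sigma$ cut off a collar $\Sigma\times I$. In the second case, take the frontiers of regular neighbourhoods of the sets $\alpha_i\cup\Delta_i$. By Theorem~\ref{thm:glue}, $\Sk(M)$ is a sum over simple labels on these discs. Each summand is the tensor product of a vector space with a skein module of $\Sigma\times I$ having fixed labels outside $\Sigma\times0$. The latter module is representable.
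\end{proof}

\subsection{Encircling loops}\label{sec:loops}
A loop labelled $V$ around a strand labelled $V_\lambda$ acts as a scalar $c_\lambda(V)$, and $c_0(V)$ is the quantum dimension of $V$. Up to conventions, $c_\lambda$ evaluates characters at $q^{2(\lambda+\rho)}$. Hence $c_\lambda\neq c_0$ for $\lambda\neq0$.

Let $A$ be an annulus. Inserting a $V$-labelled loop close to one of its two boundary circles is an endomorphism of the identity functor of $\SkCat(A)$. These \emph{boundary loops} therefore act on all $A$-modules, and they act on $\Ext$ groups in the same way through either argument.

\section{Derived skein modules of marked 3-manifolds}

We compute $\bS(M)$ by cutting along the frontier of a neighbourhood of a large graph. The graphs in $M$ form a directed set under inclusion, and this makes the answer canonical.

\subsection{Graphs and transition maps}
A \emph{graph} in a marked manifold $(M,P)$ is a compact polyhedron $\Gamma\subset M\setminus P$ of dimension at most one, each of whose components meets the wall. Edges may lie in the wall. Let $N$ be a regular neighbourhood of $\Gamma$, missing $P$ and meeting $\partial M$ regularly. Write $F$ for its frontier and $X$ for its exterior. Each component of $N$ is a handlebody meeting the wall, so $F$ is a cut. Put
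\[T(\Gamma,N)=\Sk(N)\Lot F\Sk(X)\in\cD(P).\]

Suppose that $\Gamma\subset\Gamma'$, and that $N$ lies in the interior of $N'$ relative to $M$. Let $K$ be the piece between $F$ and $F'$. Cutting across the new edges shows that $K$ is a compression body over $F$. By Lemma~\ref{lem:free}, the gluing maps
\begin{equation}\label{eq:transition}
T(\Gamma',N')\xleftarrow{\ \sim\ }\Sk(N)\Lot F\Sk(K)\Lot{F'}\Sk(X')\longrightarrow T(\Gamma,N)
\end{equation}
define a \emph{transition map} $T(\Gamma',N')\to T(\Gamma,N)$.

For three nested neighbourhoods, the composite transition map and the direct one are both computed by the fourfold derived tensor product of the pieces, so they agree. If $\Gamma=\Gamma'$, then $K$ is a product and the transition map is invertible. Any two regular neighbourhoods of $\Gamma$ contain a third. We may therefore drop $N$ from the notation, and we obtain an inverse system $T(\Gamma)$.

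\begin{definition}
An \emph{elementary enlargement} of $\Gamma$ adds one of the following:
\begin{enumerate}[label=(\alph*)]
\item a point of the wall, or an arc in the wall meeting $\Gamma$ exactly in its two ends;
\item an arc with one end on $\Gamma$, and otherwise contained in $\operatorname{int}M\setminus\Gamma$;
\item an arc $e$ in the boundary of an embedded disc $\Delta$, where $\Delta\cap\Gamma=\overline{\partial\Delta\setminus e}$ and $\Delta\setminus\Gamma\subset\operatorname{int}M$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:elementary}
The transition map of an elementary enlargement is an isomorphism.
\end{proposition}

\begin{proof}
By \eqref{eq:transition}, it suffices to show that $\Sk(K)\Lot{F'}\Sk(X')$ has no higher homology. In cases (a) and (b) we have $K\cong F'\times I$, and Lemma~\ref{lem:free} applies.

In case (c), let $\alpha\subset F'$ be a meridian of $e$, with annular neighbourhood $A$. Then $K$ is obtained from $F'\times I$ by attaching a three-dimensional 2-handle $D^2\times I$ along $A$. The disc $\Delta\cap X'$ has its boundary on $F'$ and meets $\alpha$ once. Thus $\alpha$ is primitive in $X'$ and non-separating in $F'$. Since $F'$ has no closed component, some proper arc in $F'$ crosses $\alpha$ once. So $\alpha$ is also primitive in $F'\times I$.

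Fix labellings of $P$ and of $F$. Up to isomorphism, the labelling $y$ of $F$ avoids the 2-handle, and so lies in $F'\setminus A$. Primitivity in $F'\times I$ gives
\begin{align*}
\Sk(K;y,-)\Lot{F'}\Sk(X')
&\cong\Sk(D^2\times I)\Lot A\Sk(F'\times I;y\sqcup-,-)\Lot{F'}\Sk(X')\\
&\cong\Sk(D^2\times I)\Lot A\Sk(X';y\sqcup-).
\end{align*}
By primitivity in $X'$, the last complex has no higher homology.
\end{proof}

\subsection{Filling graphs}
Call $\Gamma$ \emph{filling} if its exterior is a compression body over $P$. Filling graphs exist: remove a collar of $P$ from $M$, triangulate the rest, and take the 1-skeleton. An elementary enlargement either leaves the exterior unchanged up to homeomorphism, or adds a three-dimensional 1-handle to it away from $P$. So it takes filling graphs to filling graphs.

\begin{lemma}\label{lem:cofinal}
Let $\Gamma$ be filling and let $\Gamma_0$ be any graph. Some sequence of elementary enlargements takes $\Gamma$ to a graph containing $\Gamma_0$.
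\end{lemma}

\begin{proof}
The exterior $X$ of $\Gamma$ is a regular neighbourhood of $P\cup\Xi$, where $\Xi$ is a 1-complex meeting $\partial X$ only in $P$. By general position we may assume that $\Xi$ misses $\Gamma_0$. Let $B\subset M$ be the exterior of a small regular neighbourhood of $P\cup\Xi$, so that $B$ contains $\Gamma_0$. The part of $B$ in $X$ is a collar on $B\cap\partial X$. Hence $B$ collapses to $N\cup(B\cap\partial M)$, and then to $\Gamma\cup(B\cap\partial M)$.

Choose a triangulation in which $\Gamma$ and $\Gamma_0$ are subcomplexes and this collapse is simplicial \cite[Chapter II]{Hu}. The 1-skeleton of $\Gamma\cup(B\cap\partial M)$ arises from $\Gamma$ by enlargements of type (a). Now run the collapse backwards. Adding a vertex and an edge changes the 1-skeleton by an enlargement of type (b). Adding an edge and a triangle changes it by one of type (c). Adding a triangle and a tetrahedron does not change it. We end with the 1-skeleton of $B$, which contains $\Gamma_0$.
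\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:derived}]
By Lemma~\ref{lem:cofinal}, the filling graphs form a directed set. Let $\Gamma\subset\Gamma'$ be filling. Choose $\Gamma_1\supset\Gamma'$ obtained from $\Gamma$ by elementary enlargements, and $\Gamma_2\supset\Gamma_1$ obtained in this way from $\Gamma'$. In the sequence
\[T(\Gamma_2)\to T(\Gamma_1)\to T(\Gamma')\to T(\Gamma)\]
both composites of two consecutive arrows are invertible, by Proposition~\ref{prop:elementary}. So all three arrows are invertible. We define $\bS(M)$ as the common value of $T(\Gamma)$ on filling graphs. Property (1) follows from Theorem~\ref{thm:glue}.

Homeomorphisms transport the whole inverse system, so they act functorially. The end of an ambient isotopy supported away from $P$ is a product of homeomorphisms, each supported in a small ball or in a small half-ball at the wall \cite[Chapter VI]{Hu}. Such a ball can be shrunk off any given graph, so there is a filling graph $\Gamma$ missing it. The homeomorphism then fixes a neighbourhood $N$ of $\Gamma$, and it acts trivially on $\Sk(X)$ by the Alexander trick. This proves (2).

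For (3), choose filling graphs $\Gamma_i\subset M_i$, with exteriors $X_i$. Discs cut $X_1\cup_\Sigma X_2$ into $P\times I$, $\Sigma\times I$ and balls. Since $\Sigma$ has no closed component, further discs cut $\Sigma\times I$ into balls. Thus $\Gamma_1\sqcup\Gamma_2$ is filling in $M$. The gluing map along $\Sigma$,
\[T(\Gamma_1)\Lot\Sigma T(\Gamma_2)\longrightarrow T(\Gamma_1\sqcup\Gamma_2),\]
is invertible because $\Sk(X_1)$ is free over $\Sigma$. Gluing maps along disjoint surfaces commute. Hence this isomorphism commutes with transition maps, and it is associative.
\end{proof}

\subsection{Local morphisms}\label{sec:local}
A \emph{region} in $M$ is a codimension zero submanifold $N$, disjoint from $P$, whose frontier $F$ is a cut. We mark $N$ by $F$. Let $N'$ be another manifold marked by $F$, and let $M'$ result from replacing $N$ by $N'$. By excision, a morphism $f:\bS(N)\to\bS(N')[j]$ in $\cD(F)$ induces
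\[f\ot\id:\bS(M)\longrightarrow\bS(M')[j].\]
This operation respects composition and homeomorphisms. By associativity of excision it is transitive for nested regions, and morphisms induced from disjoint regions commute up to the Koszul sign.

A \emph{tethered handlebody} is a marked manifold each of whose components is a handlebody whose wall consists of one or more discs.

\begin{lemma}\label{lem:tethered}
If $N$ is a tethered handlebody, then $\bS(N)=\Sk(N)$. If $N^+$ is obtained by adding a collar along the marked surface, then the induced map on graded endomorphism algebras is the identification given by shrinking the collar.
\end{lemma}

\begin{proof}
A spine with one leg to each wall disc has exterior $F\times I$, which gives the first claim. For the second, consider
\[\bS(N^+)\cong\Sk(N)\Lot F\bS(F\times I)\longrightarrow\Sk(N)\Lot F\Sk(F\times I)=\Sk(N).\]
This map intertwines $f\ot\id$ with $f$. It is an isomorphism on $H_0$, and hence an isomorphism.
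\end{proof}

\section{Duality for the annulus category}

\subsection{The vacuum module}
Let $A=S^1\times I$, and let $\h$ be the $A$-module $\Sk(D^2\times I)$. Write $\overline\h$ for the module of opposite variance given by the mirror image. Let $\oa=\bigoplus_\lambda V_\lambda^*\ot V_\lambda$ be the reflection equation algebra, and let $\cO$ be the quantized coordinate Hopf algebra of $G$. We use three known facts.

\begin{enumerate}[label=(F\arabic*)]
\item The category of $A$-modules is equivalent to that of $\oa$-modules in the ind-completion of $\cA$ \cite{BBJ1,Co}. It is also equivalent to the Drinfeld centre of this ind-completion \cite{DS,BV}, which is the category of Yetter--Drinfeld modules over $\cO$. Restriction to a disc in $A$ corresponds to the forgetful functors. Representable modules correspond to the free modules $\oa\ot V$ with $V\in\cA$, and the counit module of $\oa$ corresponds to the trivial Yetter--Drinfeld module $k$.
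\item The algebra $\cO$ is Noetherian, and $\Ext^i_\cO(k,\cO)$ is one-dimensional for $i=d$ and zero otherwise \cite[Theorem 0.1]{GZ}, \cite[\S6]{BZ}. These results are stated over $\CC$ for transcendental $q$. They descend to $k$ along an embedding of abstract fields $k\subset\CC$.
\item The algebra $\oa$ embeds, compatibly with counits, in the simply connected form $\check U$ of $U_q\mathfrak g$. The latter is free of finite rank over an Ore localization of $\oa$ \cite{JL}, \cite[Theorem 2.1]{BR}, and has finite global dimension \cite[\S2]{BG}.
\end{enumerate}

An $\oa$-module structure on the unit object $\un$ is an equivariant map $\oa\to\un$. It is determined by its values on the invariants of $\oa$, which are spanned by the labelled core loops of $A$. Consequently:
\begin{equation}\label{eq:vacuum}
\parbox{0.85\textwidth}{there is only one $A$-module with underlying object $\un$ on which the boundary loops act by quantum dimensions.}
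\end{equation}
Both $\h$ and the counit module have this property, so they agree, as in \cite{BBJ2}.

\begin{theorem}\label{thm:duality}
The module $\h$ has a finite resolution by finitely generated projective modules. There is an isomorphism, natural in $\cM\in\cD(A)$,
\[\RHom_A(\h,\cM)\cong\overline\h\Lot A\cM\,[-d].\]
\end{theorem}

\begin{proof}
We use the free and cofree Yetter--Drinfeld modules as in \cite{Bi}. The free module $V\bt\cO$ on a comodule $V$ is $V\ot\cO$, with right multiplication and with coaction
\[u\ot a\mapsto u_{(0)}\ot a_{(2)}\ot S(a_{(1)})u_{(1)}a_{(3)}.\]
It is projective, and it corresponds to $\oa\ot V$. The functor which forgets the coaction has a right adjoint $E\mapsto E\#\cO$. Here $E\#\cO=E\ot\cO$, with coaction $\id\ot\Delta$ and with action
\[(e\ot a)b=eb_{(2)}\ot S(b_{(1)})ab_{(3)}.\]

A Yetter--Drinfeld module which is finitely generated over $\cO$ is generated by a finite-dimensional subcomodule. As $\cO$ is Noetherian, $\h$ has a resolution $P_\bullet$ by free modules on objects of $\cA$. By (F3), a finite projective resolution of $k$ over $\check U$ is a flat resolution over $\oa$. So a high syzygy $J$ of $P_\bullet$ is flat and finitely presented over $\oa$, and hence projective over $\oa$. If $P_i\to J$ is the defining surjection, then $\Hom_\oa(J,P_i)\to\Hom_\oa(J,J)$ is a surjection of locally finite $U_q\mathfrak g$-modules. By semisimplicity the identity has an invariant lift. Thus $J$ is a projective $A$-module, and the first claim follows.

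Next consider the map
\[\cO\bt\cO\longrightarrow\cO\#\cO,\qquad u\ot a\longmapsto a_{(2)}\ot S(a_{(1)})ua_{(3)}.\]
The formulas above show that it is linear and colinear. Its inverse sends $a\ot u$ to $S^2(a_{(1)})uS^{-1}(a_{(3)})\ot a_{(2)}$. Since $P_\bullet$ is also a free resolution of $k$ over $\cO$, adjunction gives
\[\Ext^i_A(\h,\cO\bt\cO)\cong\Ext^i_\cO(k,\cO).\]
By the Peter--Weyl decomposition and (F2),
\[\sum_\lambda\dim_kV_\lambda\cdot\dim_k\Ext^i_A(\h,\oa\ot V_\lambda)=\delta_{i,d}.\]
Only the trivial representation of $G$ is one-dimensional. So the sole non-zero term has $i=d$ and $\lambda=0$.

Let $\h^\vee$ be the complex of modules of opposite variance obtained by applying $\RHom_A(\h,-)$ to representable modules. We have shown that $\h^\vee[d]$ is a module with underlying object $\un$. The boundary loops act on it as they act on $\h$, by Section~\ref{sec:loops}. Applying \eqref{eq:vacuum} to the oppositely oriented annulus gives $\h^\vee[d]\cong\overline\h$. Finally, the finite resolution gives $\RHom_A(\h,\cM)\cong\h^\vee\Lot A\cM$.
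\end{proof}

\subsection{Duality for handlebodies}
For a tethered handlebody $N$, let $n(N)$ be the sum over its components of $g+m-1$, where $g$ is the genus and $m$ the number of wall discs.

\begin{proposition}\label{prop:duality}
Let $N$ be a tethered handlebody with marked surface $F$, and put $n=n(N)$. Naturally in $\cM\in\cD(F)$, we have
\[\RHom_F(\Sk(N),\cM)\cong\Sk(\overline N)\Lot F\cM\,[-nd].\]
In particular, for any manifold $N'$ marked by $F$,
\begin{equation}\label{eq:hom}
\Hom_{\cD(F)}\big(\bS(N),\bS(N')[j]\big)\cong H_{nd-j}\,\bS(\overline N\cup_FN').
\end{equation}
\end{proposition}

\begin{proof}
On each component of $F$ take $g$ meridians, and $m-1$ curves parallel to all but one of the boundary circles. Then $N$ is obtained from $F\times I$ by attaching three-dimensional 2-handles along these $n$ curves. The curves have disjoint dual proper arcs in $F$, so they are primitive in $F\times I$. Let $A^n\subset F$ be the union of their annular neighbourhoods. By Lemma~\ref{lem:free}, $\Sk(N)$ is the derived induction of $\h^{\bt n}$ from $A^n$ to $F$. The same holds for $\Sk(\overline N)$ and $\overline\h^{\bt n}$. Applying Theorem~\ref{thm:duality} in each variable gives
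\begin{align*}
\RHom_F(\Sk(N),\cM)&\cong\RHom_{A^n}(\h^{\bt n},\cM)\\
&\cong\overline\h^{\bt n}\Lot{A^n}\cM\,[-nd]\cong\Sk(\overline N)\Lot F\cM\,[-nd].
\end{align*}
Formula \eqref{eq:hom} follows by excision.
\end{proof}

\begin{corollary}\label{cor:spheres}
Let $B_m$ be the complement of $m\geq1$ balls in $S^3$, with empty marking. Then $H_{(m-1)d}\,\bS(B_m)$ is one-dimensional. Moreover $\bS(B_1)=k$.
\end{corollary}

\begin{proof}
The manifold $B_m$ is the double of a ball $N$ with $m$ wall discs. By \eqref{eq:hom}, the group in question is $\End_F(\Sk(N))$. The module $\Sk(N)$ is generated by the empty skein, because $\h$ is. Its value on the empty labelling is $k$. So its endomorphisms are scalars. For the last claim, the empty graph is filling in $B_1$.
\end{proof}

Let $H$ be a connected tethered handlebody of genus $g$ with one wall disc. We write
\[\Lambda(H)=\Ext^*_F(\Sk(H),\Sk(H)).\]

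\begin{proposition}\label{prop:kunneth}
Induction from the $g$ meridian annuli is an isomorphism of graded algebras $\Ext^*_A(\h,\h)^{\ot g}\cong\Lambda(H)$. In particular $\Lambda(H)$ is finite-dimensional, and $\Lambda^0(H)=k$.
\end{proposition}

\begin{proof}
By adjunction, we must show that the map $\h^{\bt g}\to\Sk(H)|_{A^g}$ induces an isomorphism on $\Ext^*_{A^g}(\h^{\bt g},-)$. Cut $H$ along $2g$ meridian discs, one on each side of each annulus. This writes $\Sk(H)|_{A^g}$ as a direct sum over simple labels on the discs. The summand with all labels trivial is $\h^{\bt g}$. On any other summand, the boundary loops of some circle act by $c_\lambda$ with $\lambda\neq0$, whereas they act on $\h^{\bt g}$ by $c_0$. So the other summands contribute nothing.

The last assertions hold because $\h$ has finite-dimensional values, has the resolution of Theorem~\ref{thm:duality}, and has only scalar endomorphisms.
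\end{proof}

\section{Four-dimensional handle attachments}

In this section $M$ is a connected marked 3-manifold. For $i=1,2$ put
\[U_i=S^{i-1}\times D^{4-i},\qquad U_i'=D^i\times S^{3-i}.\]
An attaching map $\varphi:U_i\to\operatorname{int}M$ determines the manifold $M(\varphi)$ in which $U_i$ is replaced by $U_i'$.

\begin{definition}
A \emph{ribbon cobordism} is a finite sequence of such handle attachments and of homeomorphisms fixing the boundary. The relation of \emph{2-equivalence} is generated by the following moves.
\begin{enumerate}[label=(R\arabic*)]
\item Compose homeomorphisms, change one by an isotopy relative to the boundary, or transport an attaching map through one.
\item Reparametrize a handle by the involution $\rho$ of $D^i\times D^{4-i}$ which reflects both factors.
\item Exchange two consecutive handles with disjoint attaching regions.
\item Cancel a 1-handle against a following 2-handle whose attaching circle crosses its belt sphere once, transversally.
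\end{enumerate}
\end{definition}

These are the relations of \cite{Ju} which involve only indices 1 and 2. Isotopies of attaching maps follow from (R1), and handle slides follow from (R1) and (R3).

\subsection{The standard models}\label{sec:models}
Let $\e$ be a union of $m$ disjoint discs in $\partial U_i=\partial U_i'$, with at least one in each component. Attach tubes $\e\times I$ along $\e$ to $U_i$ and to $U_i'$, and let the free ends of the tubes be the wall. We obtain manifolds $U_i(\e)$ and $U_i'(\e)$ with the same marked surface. The first is a tethered handlebody.

\begin{lemma}\label{lem:line}
The space $\ell_i(\e)=\Hom\big(\bS(U_i(\e)),\bS(U'_i(\e))[(-1)^id]\big)$ is one-dimensional.
\end{lemma}

\begin{proof}
Since $\overline{U_i}\cup U_i'=S^3$, the union of $\overline{U_i(\e)}$ and $U_i'(\e)$ is $B_m$. We have $n(U_1(\e))=m-2$ and $n(U_2(\e))=m$. In both cases \eqref{eq:hom} identifies $\ell_i(\e)$ with $H_{(m-1)d}\,\bS(B_m)$. Now apply Corollary~\ref{cor:spheres}.
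\end{proof}

For each $i$, fix a $\rho$-invariant system $\e_i$ with exactly one disc in each component. Put $R=U_2(\e_2)$ and $R'=U_2'(\e_2)$, and choose generators
\[\theta\in\ell_1(\e_1),\qquad\Omega\in\ell_2(\e_2)=\Ext^d_F(\Sk(R),\Sk(R')).\]
A \emph{tethering} $t$ of an attaching map $\varphi$ is an extension to an embedding of $U_i(\e_i)$ as a region of $M$. In other words, we run tubes from the attaching region to the wall. By Section~\ref{sec:local}, the generator induces
\[Z_t(\varphi):\bS(M)\longrightarrow\bS(M(\varphi))[(-1)^id].\]
A \emph{local handle map} is any map obtained in this way from a fixed morphism $\bS(U_i(\e_i))\to\bS(U_i'(\e_i))[j]$, for some $j$.

\begin{lemma}\label{lem:tether}
The morphism $Z(\varphi)=Z_t(\varphi)$ does not depend on $t$.
\end{lemma}

\begin{proof}
Write $\e=\e_i$. Fix a second system $\e'$, disjoint from $\e$, with one disc in each component. A generator of $\ell_i(\e')$ defines maps $Z'_{t'}(\varphi)$ for tetherings $t'$ with feet $\e'$.

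Let $\widetilde N$ be $U_i(\e\sqcup\e')$ with a collar added along its marked surface. It contains both $U_i(\e)$ and $U_i(\e')$ as regions. So the two generators induce elements $a$ and $a'$ of the line $\ell_i(\e\sqcup\e')$. There is a homeomorphism of the model exchanging $\e$ and $\e'$, so $a'=0$ implies $a=0$. Hence $a=ca'$ for some $c\in k$. If $t$ and $t'$ have disjoint tubes, they extend to an embedding of $\widetilde N$ as a region. Transitivity then gives
\[Z_t(\varphi)=c\,Z'_{t'}(\varphi).\]

Now let $t_1,t_2$ be tetherings with feet $\e$. Choose thin tetherings $t_1',t_2'$ with feet $\e'$, such that $t_j'$ misses the tubes of $t_j$. By general position, some tethering $t_3$ with feet $\e$ misses the tubes of both $t_1'$ and $t_2'$. Then $Z_{t_1}=cZ'_{t_1'}=Z_{t_3}=cZ'_{t_2'}=Z_{t_2}$.
\end{proof}

If $\varphi$ lands in a connected region, we may tether it inside that region. So $Z(\varphi)$ is induced from the corresponding map for the region. In the same way it is compatible with gluing along any cut.

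\subsection{Cancellation}

\begin{proposition}\label{prop:cancel}
There is a non-zero scalar $c$ such that, for every cancelling pair $(\varphi,\psi)$, the composite $Z(\psi)Z(\varphi)$ is $\pm c$ times the map induced by the cancelling homeomorphism $M\to M(\varphi)(\psi)$.
\end{proposition}

\begin{proof}
The involution $\rho$ acts on the line $\ell_i(\e_i)$ by $\pm1$, so (R2) changes a handle map at most by a sign. Isotopies of attaching maps are harmless by Theorem~\ref{thm:derived}(2). After these moves, one half of the attaching solid torus of $\psi$ runs through $D^1\times S^2$ in a standard way. The other half and the two feet of $\varphi$ form an embedded copy in $M$ of one fixed ball.

Enlarge this ball and join it to the wall by a tube. We get a region $B$ which is a ball with one wall disc. Both handle maps are induced from $B$, and the cancelling homeomorphism is the identity outside $B$. The endomorphisms of $\bS(B)=\un$ are scalars. So the claim holds for some scalar $c$ independent of $M$.

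To see that $c\neq0$, take $M=(S^3)^\circ$. The marked surface of $U_1(\e_1)$ consists of two discs, so its derived category is semisimple, and $\bS(U_1(\e_1))=\un\bt\un$ is simple. Thus $\theta$ is a split monomorphism, and
\[Z(\varphi):k=S_0(S^3)\longrightarrow S_d(S^1\times S^2)\]
is injective. The attaching circle of $\psi$ is $S^1\times\mathrm{pt}$, and a tethering decomposes $(S^1\times S^2)^\circ$ as $\overline R\cup_FR$. By the naturality in Proposition~\ref{prop:duality}, the map $Z(\psi):S_d(S^1\times S^2)\to S_0(S^3)$ is identified with
\[\Omega\circ-:\Lambda^0(R)\longrightarrow\Ext^d_F(\Sk(R),\Sk(R')).\]
By Proposition~\ref{prop:kunneth} the source is spanned by the identity, which goes to $\Omega\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rescale $\theta$ so that $c=1$. Define $Z(W)$ as the composite of the maps assigned to the handles and homeomorphisms of $W$. Move (R1) preserves it, by Theorem~\ref{thm:derived}(2) and Lemma~\ref{lem:tether}. Moves (R2) and (R4) were treated in Proposition~\ref{prop:cancel}. For (R3), choose disjoint tetherings. The two handle maps are then induced from disjoint regions, and so commute up to sign. Compatibility with composition holds by definition, and compatibility with gluing was noted after Lemma~\ref{lem:tether}.
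\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By \eqref{eq:hom}, the group in (1) is $H_{d-j}\,\bS(B_1)$, and $\bS(B_1)=k$.

In a theory as in (2), the 2-handle class is non-zero, so it equals $c\,\Omega$ with $c\ne0$ by (1). The 1-handle class must have the opposite degree. By Lemma~\ref{lem:line} it is a multiple of $\theta$, and cancellation forces it to be $\pm c^{-1}\theta$.

For (3), enclose the unknot in a region $B$ which is a ball with one wall disc. The handle map is induced by a morphism $\bS(B)\to\bS(B(\varphi))[d]$. Since $n(B)=0$, formula \eqref{eq:hom} identifies such morphisms with a homology group in degree $-d$, which vanishes. This 2-handle can be cancelled by a 3-handle. A 3-handle map would therefore factor $\pm\id$ on $S_0(S^3)=k$ through zero.
\end{proof}

\section{Ribbon homology cobordisms and quantum invariants}

To prove Theorem~\ref{thm:wrt}, we show that the evaluation map cannot tell the derived Kirby colour from a certain volume class. The volume classes of a link are then computed from homology.

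\subsection{Operators attached to loops}
Put $\Lambda=\Lambda(R)$. A \emph{tethered knot} $K$ in $M$ is an embedding of $R$ as a region. It induces an algebra homomorphism $K_*$ from $\Lambda$ to the graded endomorphisms of $\bS(M)$. By Theorem~\ref{thm:derived}(2), $K_*$ is invariant under isotopy.

It is also independent of the framing. A change of framing precomposes $K$ with twists along a meridian disc of $R$. We may take this disc away from the meridian annulus of Proposition~\ref{prop:kunneth}, and from the 2-handle which it bounds. That proposition then shows that the twist acts trivially on $\Lambda$.

Let $H$ be a connected tethered handlebody of genus $g$ with one wall disc. Present it as a thickened disc with $g$ holes, and let $K_1,\dots,K_g$ be the standard disjoint tethered cores around the holes, with any orientations. Write $Q(H)$ for the space of indecomposables of the connected graded algebra $\Lambda(H)$, and put $Q=Q(R)$.

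\begin{proposition}\label{prop:exterior}
\leavevmode
\begin{enumerate}
\item The maps $K_{i*}$ give an isomorphism $\Lambda^{\ot g}\cong\Lambda(H)$.
\item If a tethered knot $K\subset H$ is homologous to $\sum_ia_iK_i$, then $K_*=\sum_ia_iK_{i*}$ as maps $Q\to Q(H)$.
\item The algebra $\Lambda$ is an exterior algebra on $r\geq1$ generators of odd degree, and its top degree is $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Filling all holes but the $i$th embeds $H$ as a region in a copy of $R$. This gives a homomorphism $p_i:\Lambda(H)\to\Lambda$. We have $p_iK_{i*}=\id$ by Lemma~\ref{lem:tethered}. For $j\neq i$ the knot $K_j$ lands in a ball with one wall disc, so $p_iK_{j*}$ factors through $k$. Hence $Q^{\oplus g}\to Q(H)$ is injective. By Proposition~\ref{prop:kunneth} both spaces have the same dimension, so it is bijective. Therefore $\Lambda^{\ot g}\to\Lambda(H)$ is surjective, and it is bijective by another count of dimensions.

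(2) First let $g=2$, and suppose that $K$ becomes isotopic to the oriented core in both fillings. Then $p_1K_*=p_2K_*=\id$, and so
\begin{equation}\label{eq:sum}
K_*=K_{1*}+K_{2*}\quad\text{on }Q.
\end{equation}
This applies to the band sum of $K_1$ and $K_2$. It also applies to both resolutions of a planar figure eight curve around the two holes, when $K_1$ and $K_2$ are oriented as its lobes.

Now let $H$ be arbitrary. A tethered knot with one double point has a neighbourhood which is a copy of the figure eight model. By \eqref{eq:sum} and transitivity, a crossing change does not alter $K_*:Q\to Q(H)$. Two tethered knots with the same class in $\pi_1(H)$ are related by isotopies and crossing changes, once their tethers have been shortened by isotopy. So $K\mapsto K_*$ is a function $\pi_1(H)\to\Hom(Q,Q(H))$. The band sum case of \eqref{eq:sum} shows that it is a homomorphism.

(3) Two disjoint parallel cores in $R$ both induce the identity of $\Lambda$, so $\Lambda$ is graded commutative. The band sum gives an algebra homomorphism $\Lambda\to\Lambda\ot\Lambda$ for which the augmentation is a counit. By Hopf's theorem \cite[Theorem 3C.4]{Ha}, a finite-dimensional connected algebra of this kind in characteristic zero is exterior on odd generators. By \eqref{eq:hom} we have $\Lambda^j=0$ for $j>d$, and $\Lambda^d=\Sk(S^1\times S^2)$. The latter space is one-dimensional \cite[Corollary 3]{GJS}.
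\end{proof}

\begin{remark}
We expect that $\Lambda\cong H^*(G)$, in line with the computations of \cite{Bai}, so that $r$ is the rank of $G$. This will not be needed.
\end{remark}

\subsection{Comparison with the Kirby colour at roots of unity}
We recall the surgery formula \cite{Tu}. In the modular category at $\xi_j$, put
\[\omega=\eta\sum_\lambda\dim(V_\lambda)V_\lambda,\qquad\eta^{-2}=\sum_\lambda\dim(V_\lambda)^2,\]
where the sums run over the simple objects and $\dim$ is the quantum dimension. Let $\kappa$ be the value of the $(+1)$-framed unknot labelled $\omega$. If $Y$ is surgery on a link $L'\subset S^3$, and $x$ is a skein in the complement of $L'$, then
\[\tau_j(Y,x)=\kappa^{-\sigma(L')}\langle L'_\omega\cup x\rangle.\]
We regard $\eta$ and $\kappa$ as elements of $\cK$. Each object and morphism of $\cA$ specializes at all but finitely many $\xi_j$, which is why $\ev_Y$ is well defined.

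Let $Y'$ be obtained from $Y$ by attaching 2-handles along a link $L$, and let $\sigma$ be the signature of this cobordism. By additivity of the signature, for a skein $x$ in the complement of $L$ we have
\begin{equation}\label{eq:surgery}
\tau_j(Y',x)=\kappa^{-\sigma}\tau_j(Y,L_\omega\cup x).
\end{equation}

Proposition~\ref{prop:duality} gives an isomorphism, natural in the $F$-module $\cM$,
\[\delta:\Ext^d_F(\Sk(R),\cM)\cong\Sk(\overline R)\ot_F\cM.\]
Write $\varnothing$ for the empty skein. We normalize $\Omega$, and define a class $\vol\in\Lambda^d$, by
\[\delta(\Omega)=\varnothing\ot\varnothing\in\Sk(\overline R)\ot_F\Sk(R'),\qquad
\delta(\vol)=\varnothing\ot\varnothing\in\Sk(\overline R)\ot_F\Sk(R).\]
The normalization of $\Omega$ does not affect $Z(W)$ when $\chi(W)=0$. For a link $L$ with disjointly tethered components $L_1,\dots,L_n$, put $\vol_L=\prod_iL_{i*}(\vol)$. Write $Z(L)$ for the map attached to the 2-handles along $L$.

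\begin{proposition}\label{prop:compare}
As maps $S_{nd}(Y)\to\cK$, we have
\[\ev_{Y'}\circ\, Z(L)=\pm\,\kappa^{-\sigma}\eta^n\,\ev_Y\circ\vol_L.\]
\end{proposition}

\begin{proof}
Let $\Sk_j$ denote skein modules for the modular category at $\xi_j$. Specialization makes
\[\cV=\prod_j\Sk_j(R)\Big/\bigoplus_j\Sk_j(R)\]
into a module over the generic skein category of $F$, with a commuting action of $\cK$. It also gives a module map $\pi:\Sk(R)\to\cV$. There is a second module map $\pi':\Sk(R')\to\cV$. It pushes a skein into a collar of $F$, places this collar in $R$, and adds the core of $R$ labelled $\omega$. It is well defined by the handle slide property of $\omega$. We claim that
\begin{equation}\label{eq:key}
\pi'\circ\Omega=\eta\,(\pi\circ\vol)\qquad\text{in }\Ext^d_F(\Sk(R),\cV).
\end{equation}

Under $\delta$, the two sides become $\varnothing\ot\omega$ and $\varnothing\ot\eta\varnothing$. Let $m_s$ be the meridian of $R$, drawn on $F$ and labelled by the $s$th fundamental representation $E_s$. At each level, the core labelled $V_\lambda$ is an eigenvector of every $m_s$. The $E_s$ generate the fusion ring, and the $S$-matrix is invertible. So for $\lambda\neq0$ some $m_s$ has an eigenvalue different from $\dim E_s$ on this core. Hence there are elements $y_s\in\cV$ with
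\[\omega-\eta\varnothing=\sum_s(m_s-\dim E_s)\,y_s.\]
The sum has finitely many terms, independently of the level. The meridian bounds a disc in $\overline R$, so $m_s-\dim E_s$ annihilates $\varnothing\in\Sk(\overline R)$. This proves \eqref{eq:key}.

Let $X\subset Y^\circ$ be the exterior of the tethered link. Gluing, and applying $\tau_j(Y,-)$ at each level, defines a map
\[p:\cV^{\bt n}\ot_{F^{\sqcup n}}\Sk(X)\longrightarrow\cK\]
which is $\cK$-linear in each factor $\cV$. By definition $p\circ(\pi^{\bt n}\ot\id)=\ev_Y$. By \eqref{eq:surgery}, $p\circ(\pi'^{\bt n}\ot\id)=\kappa^{\sigma}\ev_{Y'}$. Take the $n$th tensor power of \eqref{eq:key} and tensor it with $\bS(X)$. This gives an equality of two morphisms
\[\bS(Y^\circ)\longrightarrow\cV^{\bt n}\Lot{F^{\sqcup n}}\bS(X)\,[nd].\]
Now take $H_{nd}$ and apply $p$.
\end{proof}

\subsection{Homology cobordisms and concordances}

\begin{proof}[Proof of Theorem~\ref{thm:wrt}]
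After a 2-equivalence, $W$ consists of $n$ 1-handles followed by $n$ 2-handles along a link $L$. We may attach all the 1-handles in a region $B$ which is a ball with one wall disc. Let $Y=Y_-\#\,n(S^1\times S^2)$ be the middle level. Let $L^0\subset Y$ be the standard link which cancels the 1-handles. Fix $x\in\Sk(Y_-)$, and let $y\in S_{nd}(Y)$ be its image under the 1-handle maps.

Choose a Heegaard handlebody of $Y_-$, of genus $g$, with its tethered cores outside $B$. These cores and those of $L^0$ are the standard cores of a Heegaard handlebody $H$ of $Y$. We view $H$ as a region of $Y^\circ$ with one wall disc. Since its exterior is a handlebody, we may isotope the tethered link $L$ into $H$.

The algebra $\Lambda(H)=\Lambda^{\ot n}\ot\Lambda^{\ot g}$ acts on $S_*(Y)$. An element of positive degree in $\Lambda^{\ot g}$ commutes up to sign with the 1-handle maps, since it is induced from outside $B$. It kills $x$, since $S_*(Y_-)$ vanishes in negative degrees. So it kills $y$, and the map $a\mapsto a\cdot y$ factors through the projection $\Lambda(H)\to\Lambda^{\ot n}$.

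Compose this projection with the homomorphism $\Lambda^{\ot n}\to\Lambda(H)$ induced by $L$. We get an endomorphism of the exterior algebra $\Lambda^{\ot n}$. By Proposition~\ref{prop:exterior}(2), it acts on indecomposables by $C\ot\id_Q$, where $C$ is the matrix of intersection numbers of $L$ with the belt spheres of the 1-handles. So it acts in top degree by $\det(C)^r$, and
\[\vol_L\cdot\, y=\pm\det(C)^r\vol_{L^0}\cdot\, y.\]
The matrix $C$ is the differential of the handle complex of $(W,Y_-)$. Hence $|\det C|=|H_1(W,Y_-;\mathbb Z)|$.

The 2-handle cobordisms of $L$ and of $L^0$ have signature zero, because each completes the 1-handles to a rational homology cobordism. Applying Proposition~\ref{prop:compare} to both links gives
\begin{align*}
\ev_{Y_+}(Z(W)x)&=\pm\,\eta^n\ev_Y(\vol_L\cdot\, y)\\
&=\pm\det(C)^r\,\eta^n\ev_Y(\vol_{L^0}\cdot\, y)=\pm\det(C)^r\ev_{Y_-}(Z(L^0)y).
\end{align*}
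By cancellation, $Z(L^0)y=\pm x$. None of the signs depends on $x$.
\end{proof}

Corollary~\ref{cor:span} follows at once.

\begin{proof}[Proof of Corollary~\ref{cor:jones}]
The exterior of a ribbon concordance is built on the exterior of $L_-$, with one 1-handle for each birth and one 2-handle for each saddle \cite{Go}. Remove a ball from $S^3\setminus L_-$, and tether the components of $L_-$ to it. By general position the handles avoid the ball and the tethers. We obtain a ribbon cobordism $W:M_-\to M_+$ between the exteriors of the tethered links, with $\chi(W)=0$. Put $x=Z(W)(\varnothing)$.

Gluing the tethered solid tori back in gives a ribbon structure $\widehat W$ on $S^3\times I$. Since $Z$ is compatible with gluing,
\[Z(\widehat W)\big(L_-^{\boldsymbol\lambda}\big)=L_+^{\boldsymbol\lambda}\cup x\qquad\text{in }\Sk(S^3)=k,\]
for every $\boldsymbol\lambda$. The map $\ev_{S^3}$ is injective, so Theorem~\ref{thm:wrt} gives $Z(\widehat W)=\pm\id$. It remains to absorb this sign into $x$.
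\end{proof}

\end{document}
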